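\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\def\re{{\mathbb R}}
\def\hy{{\mathbb H}}
\def\Vol{\operatorname{Vol}}

\begin{document}

\title[Isoperimetric regions in products of hyperbolic spaces]{Isoperimetric regions and soap bubbles in products of two hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isoperimetric problem in $\hy^m\times\hy^n$ and $\hy^m\times\re^n$, for all $m,n\geq 2$ and all curvatures of the factors. For each volume there is exactly one isoperimetric region up to isometries. These regions form a nested family of strictly convex balls, and their boundaries are the only closed connected embedded hypersurfaces of constant mean curvature. This answers, for these spaces, the uniqueness questions raised by Hsiang and Hsiang.
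\end{abstract}

\maketitle

\section{Introduction}

The {\it isoperimetric profile} of a Riemannian manifold $M$ of infinite volume is the function
$$I_M(v)=\inf\{P(E): E\subset M,\ \Vol(E)=v\},$$
where $P$ denotes the perimeter. A set attaining the infimum is an {\it isoperimetric region}; sets are identified when they differ by a null set. The regular part of the boundary of such a region has constant mean curvature. A closed connected embedded hypersurface of constant mean curvature is called a {\it soap bubble}. For us the mean curvature is the sum of the principal curvatures.

In Euclidean and real hyperbolic space, isoperimetric regions are geodesic balls, and by A. D. Alexandrov's theorem \cite{Al} soap bubbles are geodesic spheres. W.-T. Hsiang and W.-Y. Hsiang \cite{HH} asked how much of this survives in other non-compact symmetric spaces. Is an isoperimetric region determined up to congruence by its volume? Is a soap bubble determined by its mean curvature? For products of two Euclidean or hyperbolic spaces they showed that both objects are invariant under $O(m)\times O(n)$, which leads to an ordinary differential equation in a quadrant. If one factor is a line, this equation has a first integral and uniqueness is known: see \cite{HH}, and the paper of R. de Lima, M. F. Elbert and B. Nelli \cite{LEN}, which fills a gap in the isoperimetric statement. If both factors have dimension at least two, that integral is lost. To our knowledge neither question has been settled in this case, even in $\hy^2\times\hy^2$.

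There is a general way to pass from the profiles of the factors to the profile of a product. One replaces each slice of a region by a model ball of the same volume, and the product theorem of A. Ros \cite{Ros} guarantees that the perimeter does not increase. J. Petean and J. M. Ruiz \cite{PR} used this replacement repeatedly, together with monotonicity properties of profiles, to estimate $I_{S^2\times\re^2}$ and then a Yamabe constant. We start from the same idea. In our spaces the replacement loses nothing and its equality case can be determined. The main work is to show that the resulting planar problem has only one solution.

Throughout the article each of $X^m$ and $Y^n$ is a Euclidean space or a rank one symmetric space of non-compact type, with any scaling of its metric. We assume $m,n\geq2$ and put $N=m+n$. Fix a point in each factor, let $x$ and $y$ be the distances to these points, and let $o\in X\times Y$ be the point where $x=y=0$. A {\it centered bubble} is a smooth soap bubble which is the preimage under $(x,y)$ of an arc from $(x_0,0)$ to $(0,y_0)$, with $x_0,y_0>0$, along which $x$ is non-increasing and $y$ is non-decreasing. In Section 2 we classify them:

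\begin{Theorem}\label{T1}
For every $v>0$ there is exactly one centered bubble $\Sigma_v=\partial\Omega_v$ with $\Vol(\Omega_v)=v$. Its second fundamental form is positive definite. The family $\Sigma_v$ is smooth in $v$ and has everywhere positive outward normal velocity, and its mean curvature satisfies $H'(v)<0$.
\end{Theorem}

To symmetrize we need the following property of the factors:

\medskip
\noindent (B) {\it The isoperimetric regions of $X$ and of $Y$ are exactly the geodesic balls.}
\medskip

\noindent This is classical for Euclidean and real hyperbolic spaces (see \cite{Rit}). Let $\bar h_1$ and $\bar h_2$ be the mean curvatures of the horospheres of $X$ and $Y$, equal to zero for a Euclidean factor, and set
$$H_\infty=\sqrt{\bar h_1^2+\bar h_2^2}.$$
For $\hy^m\times\hy^n$ with factors of curvature $-1$ this is $\sqrt{(m-1)^2+(n-1)^2}$. In Section 3 we prove:

\begin{Theorem}\label{T2}
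Assume {\rm (B)}. The isoperimetric regions of volume $v$ in $X\times Y$ are exactly the images of $\Omega_v$ under isometries. The profile $I=I_{X\times Y}$ is smooth and strictly concave, $I'=H$ decreases from $+\infty$ to $H_\infty$, and $I(v)/v^{(N-1)/N}$ is non-decreasing. The hypersurfaces $\Sigma_v$ foliate $(X\times Y)\setminus\{o\}$.
\end{Theorem}

Combining these results with the reflection argument of \cite{HH}, recalled at the end of Section 3, we obtain:

\begin{Theorem}\label{T3}
Suppose that each of $X$ and $Y$ is a Euclidean or a real hyperbolic space. Then $X\times Y$ contains a soap bubble of mean curvature $H$ if and only if $H>H_\infty$. This soap bubble is unique up to isometries, and it bounds an isoperimetric region.
\end{Theorem}

For complex, quaternionic and octonionic hyperbolic spaces, (B) is the Gromov--Ros conjecture, which is the subject of the recent preprint of D. Kalaj \cite{Ka}. Given his theorem, Theorem \ref{T2} applies to all the products considered here. Nothing else in the article depends on \cite{Ka}.

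For comparison, exact results on products have mostly required a one-dimensional factor, as in \cite{HH,LEN}, in the work of R. Pedrosa and M. Ritor\'e \cite{PeRi}, and in Pedrosa's solution for $S^n\times\re$ \cite{Pe}. For two factors of higher dimension the results are mainly estimates for the profile, such as those of F. Morgan \cite{Mo2} and of \cite{PR,RV}. Uniqueness fails in $S^n\times\re$, where a ball and a cylindrical section can have the same volume and perimeter. Our proof uses the sign of the curvature through the convexity of $r\coth r$. The main new ingredient is the identity (\ref{key}), which shows that stretching one factor changes the mean curvature of a centered bubble monotonically along its generating arc. The way we exploit it follows the sign-change arguments used by M. K. Kwong \cite{Kw} for ground states of semilinear equations. We do not treat products of three or more factors, or irreducible spaces of higher rank.

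\section{The centered bubbles of $X\times Y$}

This section contains the proof of Theorem \ref{T1}. We first collect some properties of the factors. The geodesic sphere of radius $r$ in $X$ has principal curvatures $c_j\coth(c_jr)$, $1\leq j\leq m-1$, for some constants $c_j\geq0$; this is read as $1/r$ when $c_j=0$. Its area is a constant multiple of $w_1(r)$ and its mean curvature is $h_1(r)$, where
$$w_1(r)=\prod_j\frac{\sinh(c_jr)}{c_j},\qquad h_1=\frac{w_1'}{w_1}=\sum_j c_j\coth(c_jr).$$
Put
$$p_1=-h_1',\qquad k_1=(rh_1)',\qquad \zeta_1(r)=\frac1{w_1(r)}\int_0^rw_1 .$$
These functions have the following properties.
\begin{enumerate}
\item[(a)] $h_1\geq (m-1)/r$, and $h_1$ decreases strictly to $\bar h_1$. The function $p_1$ is positive and decreasing, $p_1(0^+)=+\infty$, and $p_1\leq (m-1)/r^2$.
\item[(b)] $k_1$ is non-negative and non-decreasing.
\item[(c)] $h_1\zeta_1\leq1$ and $0\leq\zeta_1'\leq 1/m$.
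\end{enumerate}
Property (a) is immediate. Property (b) holds because $r\coth r$ is even and
$$(r\coth r)''=2(r\coth r-1)/\sinh^2r\geq0 .$$
For (c), note that $\zeta_1'=1-h_1\zeta_1$ and $w_1(r)=\int_0^r h_1w_1\geq h_1(r)\int_0^rw_1$. Moreover (a) gives $p_1\leq h_1^2/(m-1)$, so $(w_1/h_1)'\leq \frac m{m-1}w_1$, and integration yields $h_1\zeta_1\geq (m-1)/m$. The corresponding functions for $Y$ carry the subscript $2$.

The product of the isotropy groups of the factors acts transitively on the level sets of $(x,y)$. So we call a function or a set {\it invariant} if it depends only on $(x,y)$.

Let $\Sigma$ be a centered bubble. Parametrize its arc by arclength $s\in[0,\ell]$, starting at $(x_0,0)$, and write the outer normal as $(\cos\alpha,\sin\alpha)$. Then
$$x'=-\sin\alpha,\qquad y'=\cos\alpha,\qquad 0\leq\alpha\leq\pi/2 .$$
Since $\Sigma$ is smooth, $\alpha(0)=0$ and $\alpha(\ell)=\pi/2$. From now on the functions with subscript $1$ are evaluated at $x(s)$, and those with subscript $2$ at $y(s)$. With $\kappa=\alpha'$, the mean curvature equation is
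\begin{equation}\label{cmc}
H=\kappa+A+B,\qquad A=h_1\cos\alpha,\quad B=h_2\sin\alpha .
\end{equation}
Up to a constant, the area element of $\Sigma$ is $w\,ds$ with $w=w_1w_2$. This weight vanishes at both endpoints, and $w'/w=h_2\cos\alpha-h_1\sin\alpha$. We have
\begin{equation}\label{AB}
A'=\sin\alpha\,(p_1\cos\alpha-h_1\kappa),\qquad B'=\cos\alpha\,(h_2\kappa-p_2\sin\alpha).
\end{equation}
Differentiating (\ref{cmc}) therefore gives
\begin{equation}\label{wk}
(w\kappa)'=w\,(p_2-p_1)\sin\alpha\cos\alpha .
\end{equation}
Interchanging the factors reverses the arc and replaces $\alpha$ by $\pi/2-\alpha$. We will use this symmetry several times.

\subsection{Proof that $\kappa>0$ on $[0,\ell]$}

Letting $s\to0$ in (\ref{cmc}) we get $H=h_1(x_0)+n\kappa(0)$. Suppose that $\kappa(0)=0$, and let $M(s)=\max_{[0,s]}\sin\alpha$. For small $s$ we then have
$$|H-A|\leq C(|x-x_0|+\sin^2\alpha)\leq CM(s).$$
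By (\ref{cmc}), $(w_2\sin\alpha)'=w_2\cos\alpha\,(H-A)$. Since $w_2$ is non-decreasing along the arc, it follows that $M(s)\leq CsM(s)$. So $\alpha$ vanishes near $s=0$. By uniqueness for (\ref{cmc}) in the open quadrant, the whole arc lies on the line $x=x_0$, which is absurd. Thus $\kappa(0)\neq0$, and by symmetry $\kappa(\ell)\neq0$.

By (a), $p_2-p_1$ is non-increasing along the arc, and goes from $+\infty$ to $-\infty$. So (\ref{wk}) shows that $w\kappa$ is first non-decreasing and then non-increasing. It vanishes at both ends, hence $\kappa\geq0$. An interior zero of $\kappa$ would force $\kappa$ to vanish on an interval reaching an endpoint, which we have excluded. Therefore $\kappa>0$ on $[0,\ell]$.

The other principal curvatures of $\Sigma$ are those of the geodesic spheres of $X$ multiplied by $\cos\alpha$, and those of the geodesic spheres of $Y$ multiplied by $\sin\alpha$. At the endpoints the indeterminate ones tend to $\kappa$. So the second fundamental form is positive definite.

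\subsection{Proof that the Jacobi operator is invertible and $L^{-1}1>0$}

Under an invariant variation with outward normal velocity $\varphi$, the angle $\alpha$ changes at the rate $-\varphi'$ and $\kappa$ at the rate $-\varphi''-\kappa^2\varphi$. By (\ref{cmc}) the mean curvature changes at the rate $-L\varphi$, where
$$L\varphi=\frac{(w\varphi')'}{w}+b\varphi,\qquad b=\kappa^2+p_1\cos^2\alpha+p_2\sin^2\alpha>0 .$$
Thus $L$ is the Jacobi operator of $\Sigma$ acting on invariant functions. We denote its quadratic form by
$$Q(\varphi)=\int_0^\ell(\varphi'^2-b\varphi^2)\,w\,ds .$$
Note that $Q(1)<0$. From (\ref{wk}) we obtain
\begin{equation}\label{Lsin}
L(\cos\alpha)=p_1\cos\alpha,\qquad L(\sin\alpha)=p_2\sin\alpha .
\end{equation}

Consider the normal components of the smooth vector fields $x\,\partial_x$ and $y\,\partial_y$,
$$f_1=x\cos\alpha,\qquad f_2=y\sin\alpha,$$
and put $g_i=Lf_i$. These are smooth invariant functions on $\Sigma$. By Subsection 2.1, $f_1$ decreases strictly to $0$ and $f_2$ increases strictly from $0$.

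\begin{Lemma}\label{mono}
The function $g_1$ is strictly increasing and the function $g_2$ is strictly decreasing.
\end{Lemma}

\begin{proof}
By symmetry it is enough to consider $g_2$. Using (\ref{Lsin}), $y''=-\kappa\sin\alpha$ and (\ref{cmc}),
\begin{align*}
g_2&=yp_2\sin\alpha+2\kappa\cos^2\alpha+\sin\alpha\,\big(-\kappa\sin\alpha+h_2\cos^2\alpha-h_1\sin\alpha\cos\alp\big)\\
&=yp_2\sin\alpha+2\kappa\cos^2\alpha-H\sin^2\alpha+B .
\end{align*}
Since $yp_2=h_2-k_2$, this reads
$$g_2=-G-k_2\sin\alpha,\qquad G=H\sin^2\alpha-2\kappa\cos^2\alpha-2B .$$
We differentiate $G$, using $\kappa'=-A'-B'$ and then (\ref{AB}):
\begin{align*}
G'&=2\kappa(H+2\kappa)\sin\alpha\cos\alpha+2A'\cos^2\alpha-2B'\sin^2\alpha\\
&=2\sin\alpha\cos\alpha\,\big(\kappa(H+2\kappa)+p_1\cos^2\alpha-\kappa A+p_2\sin^2\alpha-\kappa B\big).
\end{align*}
As $H-A-B=\kappa$, we arrive at
\begin{equation}\label{key}
G'=2\sin\alpha\cos\alpha\,\big(3\kappa^2+p_1\cos^2\alpha+p_2\sin^2\alpha\big).
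\end{equation}
So $G'>0$ on $(0,\ell)$. Finally $k_2\sin\alpha$ is non-decreasing, by (b) and because $y$ and $\alpha$ increase.
\end{proof}

\begin{Lemma}\label{jacobi}
The operator $L$ is invertible on invariant functions, and the solution of $L\varphi=1$ is positive on $\Sigma$.
\end{Lemma}

\begin{proof}
For $z\in(0,\ell)$ let $\mu_-(z)$ and $\mu_+(z)$ be the first Dirichlet eigenvalues of the negative of the Jacobi operator on the domains $\{s<z\}$ and $\{s>z\}$ of $\Sigma$. The corresponding eigenfunctions are invariant. The function $\mu_-$ is continuous and strictly decreasing, and it is positive for small $z$. By (\ref{Lsin}) we have $Q(\cos\alpha)<0$, so the test functions $(\cos\alpha-\epsilon)_+$ show that $\mu_-(z)<0$ for $z$ close to $\ell$. Hence $\mu_-$ has a unique zero $z_-$. Likewise $\mu_+$ is strictly increasing and has a unique zero $z_+$.

We will use the following fact, and its analogue for $\mu_+$. For a smooth invariant function $f$,
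\begin{equation}\label{super}
f>0\ \text{ and }\ Lf<0\ \text{ on }[0,z)\quad\Longrightarrow\quad\mu_-(z)>0 .
\end{equation}
Indeed, if $\phi>0$ is the first eigenfunction, Green's formula gives
$$\mu_-(z)\int_0^z\phi fw=-\int_0^z\phi\,(Lf)\,w-(wf\phi')(z)>0 .$$

\medskip
\noindent{\it Step 1: $z_+<z_-$.}
If $g_1(z_-)\leq0$, then $Lf_1<0$ on $[0,z_-)$ by Lemma \ref{mono}, and (\ref{super}) contradicts $\mu_-(z_-)=0$. By this and the symmetric argument,
$$g_1(z_-)>0,\qquad g_2(z_+)>0 .$$
Suppose that $z:=z_-\leq z_+$. Then $g_2(z)>0$ as well, and we may define
$$\psi=\frac{f_1}{g_1(z)}-\frac{f_2}{g_2(z)} .$$
This function is strictly decreasing. By Lemma \ref{mono}, $L\psi<0$ on $[0,z)$ and $L\psi>0$ on $(z,\ell]$. If $\psi(z)\geq0$, then (\ref{super}) gives $\mu_-(z)>0$, which is false. If $\psi(z)<0$, then the analogue of (\ref{super}), applied to $-\psi$, gives $\mu_+(z)>0$. This is also false, because $z\leq z_+$.

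\medskip
\noindent{\it Step 2: invertibility.}
Choose $z\in(z_+,z_-)$. Both $\mu_-(z)$ and $\mu_+(z)$ are positive, so $Q$ is positive definite on the invariant functions that vanish at $s=z$. These form a subspace of codimension one. Hence
\begin{equation}\label{index}
\text{there is no two-dimensional space on which }Q\leq0 .
\end{equation}
If $L$ had a non-zero element in its kernel, that element and the constant $1$ would span such a space. So $L$ is injective, and by the Fredholm alternative it is invertible.

\medskip
\noindent{\it Step 3: positivity.}
Let $L\varphi=1$ and put $\psi=\varphi-f_2/g_2(z_+)$. By Lemma \ref{mono}, $L\psi$ is negative on $[0,z_+)$ and positive on $(z_+,\ell]$. Let $\phi>0$ be the first eigenfunction on $\{s>z_+\}$, so that $L\phi=0$ and $\phi'(z_+)>0$. Then
$$0<\int_{z_+}^\ell\phi\,(L\psi)\,w=(w\phi'\psi)(z_+),$$
and so $\psi(z_+)>0$. Let $\psi^-$ be equal to $\max(-\psi,0)$ on $[0,z_+]$ and to zero elsewhere. We have $Q(\psi^-)=\int\psi^-(L\psi)\,w\leq0$, while $\mu_-(z_+)>0$ by Step 1. Thus $\psi^-=0$, and the strong maximum principle gives $\psi>0$ on $[0,z_+]$. In particular $\varphi>0$ on $[0,z_+]$. By symmetry $\varphi>0$ on $[z_-,\ell]$.

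If $\varphi$ were non-positive at some point in between, the set $\{\varphi>0\}$ would have two distinct components $J_1$ and $J_2$. Integration by parts gives $Q(\varphi 1_{J_i})=-\int_{J_i}\varphi w<0$. These two functions live on disjoint intervals, which contradicts (\ref{index}).
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

We will deform an arbitrary centered bubble to a small round sphere. This needs two more lemmas. The first one compares volume and perimeter.

\begin{Lemma}\label{mink}
A centered bubble of mean curvature $H$ and area $P$, enclosing volume $V$, satisfies
$$\frac{N-1}{N}\,P\leq HV\leq P .$$
\end{Lemma}

\begin{proof}
The vector fields $\zeta_1\partial_x$ and $\zeta_2\partial_y$ have divergence $1$. The first variation formula, applied to each of them, gives
$$HV=\int_\Sigma(1-\zeta_1'\cos^2\alpha)=\int_\Sigma(1-\zeta_2'\sin^2\alpha).$$
By (c) we get $HV\leq P$, together with $mHV\geq mP-\int_\Sigma\cos^2\alpha$ and $nHV\geq nP-\int_\Sigma\sin^2\alpha$. Adding the last two inequalities completes the proof.
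\end{proof}

Identify $X\times Y$ with $\re^m\times\re^n$ by normal coordinates at $o$. Let $\gamma_t$, $t\geq0$, be the metric obtained by replacing all the constants $c_j$ by $tc_j$. This is a smooth family of metrics, all of the type under consideration, and $\gamma_0$ is Euclidean. For $t>0$ the dilation by $1/t$ is an isometry from $t^{-2}\gamma_1$ to $\gamma_t$.

\begin{Lemma}\label{comp}
Let $\Sigma_j$ be centered bubbles for $\gamma_{t_j}$, with $t_j\to t$. If their mean curvatures $H_j$ and enclosed volumes are bounded, then a subsequence converges smoothly to a centered bubble for $\gamma_t$.
\end{Lemma}

\begin{proof}
The Euclidean principal curvatures of $\Sigma_j$ are $\kappa$, $\cos\alpha/x$ and $\sin\alpha/y$. By (a), (\ref{cmc}) and Subsection 2.1 they lie in $(0,H_j]$. So $\Sigma_j$ bounds a centrally symmetric Euclidean convex body. By Blaschke's rolling theorem this body contains the ball of radius $1/H_j$ about the origin. Its Euclidean volume is at most its $\gamma_{t_j}$-volume, so the bodies have bounded diameter. Their boundaries are then uniformly $C^{1,1}$, and elliptic estimates for the mean curvature equation give a smoothly convergent subsequence. The limit is again a centered bubble.
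\end{proof}

We can now finish the proof of Theorem \ref{T1}.

\begin{proof}
Let $\Sigma$ be a centered bubble with mean curvature $H_0$. By Lemma \ref{jacobi} and the implicit function theorem, the invariant hypersurfaces of constant mean curvature close to $\Sigma$ form a smooth curve $\Sigma(H)$, with $H$ near $H_0$. They are centered bubbles, since the condition $\kappa>0$ on $[0,\ell]$ is open. The normal velocity with respect to $H$ is $-L^{-1}1$, which is negative everywhere. In particular the enclosed volume satisfies $V'(H)<0$.

Continue this branch for increasing $H$. The volumes decrease, so by Lemma \ref{comp} it cannot stop at a finite value of $H$. Along the branch $dP=H\,dV$, and Lemma \ref{mink} gives
\begin{equation}\label{bayle}
\frac{d\log P}{d\log V}=\frac{HV}{P}\geq\frac{N-1}N .
\end{equation}
Hence $P\leq CV^{(N-1)/N}$ for $H\geq H_0$. Using Lemma \ref{mink} again, $H\leq P/V\leq CV^{-1/N}$.

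Now dilate $\Sigma(H)$ by the factor $H$. We obtain a centered bubble for $\gamma_{1/H}$ with mean curvature $1$ and bounded enclosed volume $H^NV$. By Lemma \ref{comp} and Alexandrov's theorem, as $H\to\infty$ it converges smoothly to the Euclidean sphere $S$ of radius $N-1$ about the origin. Lemma \ref{jacobi} also applies to $S$. So, by the implicit function theorem, for each small $t$ there is exactly one invariant hypersurface close to $S$ with mean curvature $1$ for $\gamma_t$, and it is a centered bubble. This shows that centered bubbles exist, and that any two branches coincide for large $H$. The set of values of $H$ at which two branches coincide is both open and closed. Therefore there is at most one centered bubble for each value of $H$.

The values that occur form an open interval $(H_*,\infty)$, with $H_*\geq0$. We have seen that $V'(H)<0$ and that $V\to0$ as $H\to\infty$. Also $V\to\infty$ as $H\downarrow H_*$, for otherwise Lemma \ref{comp} would give a centered bubble of mean curvature $H_*$. So $H\mapsto V(H)$ is a diffeomorphism onto $(0,\infty)$, and the theorem follows.
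\end{proof}

\section{Proof of Theorems \ref{T2} and \ref{T3}}

We use standard facts on sets of finite perimeter, for which we refer to \cite{Ma,Mo1,Rit}. In a homogeneous manifold isoperimetric regions exist for every volume and are bounded. At each boundary point of such a region the tangent cones are non-trivial perimeter-minimizing cones. If one of them is a half-space, the boundary is smooth near that point.

Let $E\subset X\times Y$ be a bounded set of finite perimeter. For $\eta\in Y$ let $E_\eta\subset X$ be the slice over $\eta$. Define $E^X$ by replacing each $E_\eta$ with the geodesic ball of the same volume centered at the base point of $X$, and define $E^Y$ in the same way. These operations preserve volume. Under hypothesis (B), the Ros product theorem (\cite[Proposition 3.6]{Ros}; see \cite{MHH} for this form) states that
\begin{equation}\label{ros}
P(E^X)\leq P(E),\qquad P(E^Y)\leq P(E).
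\end{equation}
We need the equality case. The argument follows the one for Steiner symmetrization in \cite{BCF}, with harmonic functions in place of the barycenter.

\begin{Lemma}\label{equal}
Assume {\rm (B)}. Suppose that $E^X$ is the image of some $\Omega_v$ under an isometry of $Y$, and that $P(E)=P(E^X)$. Then $E$ is the image of $E^X$ under an isometry of $X$. The same holds with the factors interchanged.
\end{Lemma}

\begin{proof}
We may assume that $E^X=\Omega_v$. Let $\sigma$ be the area measure on the reduced boundary of $E$, let $\nu=(\nu_X,\nu_Y)$ be the outer normal, and let $\pi$ be the projection onto $Y$. For a smooth function $u$ on $X$ put $F_u(\eta)=\int_{E_\eta}u$, and write $F=F_1$. The divergence theorem, the coarea formula and the slicing theorem for sets of finite perimeter give
\begin{equation}\label{slice}
DF_u=-\pi_*(u\,\nu_Y\,\sigma),\qquad \pi_*(u\,|\nu_X|\,\sigma)=\Big(\int_{\partial^*E_\eta}u\Big)\,d\eta .
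\end{equation}
The function $F$ is the same for $E$ and for $\Omega_v$. It is smooth and positive on the ball $U=\{y<y_0\}\subset Y$, and it vanishes outside $U$.

On the arc of $\Sigma_v$ the angle $\alpha$ is a continuous function of $y$. So $a=\cos\alpha$ and $Z=\sin\alpha\,\partial_y$ are continuous on $\overline U$. They satisfy $a^2+|Z|^2=1$, and $a>0$ on $U$. By (\ref{slice}),
\begin{align*}
P(E)&\geq\int\big(a|\nu_X|+\langle Z,\nu_Y\rangle\big)\,d\sigma
=\int_Ua\,P(E_\eta)\,d\eta-\int\langle Z,DF\rangle\\
&\geq\int_Ua\,I_X(F)\,d\eta-\int\langle Z,DF\rangle=P(\Omega_v).
\end{align*}
The last equality is the same computation made for $\Omega_v$, where both inequalities are equalities. By hypothesis they are equalities for $E$ too. Consequently $(|\nu_X|,\nu_Y)=(a,Z)$ almost everywhere with respect to $\sigma$. Also, by (B), for almost every $\eta\in U$ the slice $E_\eta$ is a geodesic ball, with some center $c(\eta)$.

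Now let $u$ be harmonic. Its averages over a geodesic sphere or ball of $X$ equal its value at the center. Thus $F_u=u(c)F$. Since $\nu_Y=(Z/a)|\nu_X|$ over $U$, (\ref{slice}) gives
$$DF_u=-\frac Za\,I_X(F)\,u(c)\,d\eta=u(c)\,DF\qquad\text{on }U .$$
It follows that $u(c)=F_u/F$ has zero distributional derivative, so it is constant on $U$. Harmonic functions separate the points of $X$: one can use linear functions in the Euclidean case, and otherwise $e^{-\bar h_1\beta}$ with $\beta$ a Busemann function. Therefore $c$ is constant almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $E$ be an isoperimetric region of volume $v$. By (\ref{ros}), the sets $E'=E^X$ and $E''=(E')^Y$ are isoperimetric as well. The slices of $E'$ in the direction of $Y$ depend only on $x$, and they shrink as $x$ grows. So $E''$ is the preimage of a set $D\subset[0,\infty)^2$ which, together with any of its points, contains all points with smaller coordinates. In particular $o$ is an interior point of $E''$.

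We check that $\partial E''$ is smooth. At a boundary point with $x,y>0$, a tangent cone is the product of $\re^{N-2}$ with a planar minimizing cone, so it is a half-space. At a boundary point with $x=0$, the symmetry and the monotonicity of $D$ show that a tangent cone has the form
$$\{(\xi,\tau)\in\re^m\times\re:\tau<-\lambda|\xi|\}\times\re^{n-1},\qquad 0\leq\lambda<\infty .$$
Its boundary has zero mean curvature only if $\lambda=0$, so it is again a half-space. The points with $y=0$ are treated in the same way.

Thus $\partial E''$ is a centered bubble, and $E''=\Omega_v$ by Theorem \ref{T1}. Lemma \ref{equal}, applied first to $E'$ and then to $E$, shows that $E$ is congruent to $\Omega_v$. Since isoperimetric regions exist, $\Omega_v$ is one.

It follows that $I(v)=P(\Omega_v)$ is smooth, with $I'=H$ and $I''<0$. The monotonicity of $I(v)/v^{(N-1)/N}$ is (\ref{bayle}). We also have $I(v)\geq H_*v$, and $I(v)/v\to H_*$ as $v\to\infty$.

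We next show that $H_*=H_\infty$. The geodesic balls $B_R$ about $o$ satisfy
$$\frac d{dR}\Vol(B_R)=P(B_R)\geq H_*\Vol(B_R).$$
On the other hand, $w_i(r)\leq C_\epsilon e^{(\bar h_i+\epsilon)r}$ for every $\epsilon>0$, so $\Vol(B_R)$ grows at an exponential rate at most $H_\infty$. Hence $H_*\leq H_\infty$. For the opposite inequality take $\theta\in[0,\pi/2]$ and consider the vector field
$$\cos\theta\,\frac{\zeta_1(x)}{\zeta_1(x_0)}\,\partial_x+\sin\theta\,\frac{\zeta_2(y)}{\zeta_2(y_0)}\,\partial_y .$$
By (c) it has length at most $1$ on $\Omega_v$, and its divergence is at least $h_1(x_0)\cos\theta+h_2(y_0)\sin\theta$. Applying the divergence theorem and optimizing in $\theta$,
$$\frac{I(v)}v\geq\sqrt{h_1(x_0)^2+h_2(y_0)^2}>H_\infty .$$
So $H_*=H_\infty$. The same inequality now forces $x_0\to\infty$ and $y_0\to\infty$ as $v\to\infty$. By convexity the regions $\Omega_v$ exhaust $X\times Y$. They shrink to $o$ as $v\to0$, and their boundaries move with positive normal velocity, so these boundaries foliate the complement of $o$.
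\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Here (B) holds. By Theorems \ref{T1} and \ref{T2}, it is enough to show that every soap bubble $\Sigma=\partial\Omega$ is congruent to a centered one. We recall the argument of \cite{HH}.

Move the center of mass of $\Omega$ to $o$. Fix a geodesic of $X$ through the base point, and let $\Pi_\tau$, $\tau\in\re$, be the totally geodesic hypersurfaces orthogonal to it, with $\Pi_0$ passing through the base point. The reflections in $\Pi_\tau\times Y$ are isometries. Alexandrov's method gives a value of $\tau$ for which $\Omega$ is symmetric with respect to $\Pi_\tau\times Y$. It also shows that, on the side of larger parameters, the Killing field that translates along the geodesic has non-negative outer normal component on $\Sigma$. The reflection fixes the center of mass, so $\tau=0$.

As the geodesic was arbitrary, $\Omega$ is $O(m)$-invariant and $\langle\nu,\partial_x\rangle\geq0$. The same argument applies to $Y$. So $\Sigma$ is generated by a connected curve along which $x$ is non-increasing and $y$ is non-decreasing. Such a curve cannot be closed or have both ends on the same axis, and a smooth invariant hypersurface cannot pass through $o$. Hence $\Sigma$ is a centered bubble.
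\end{proof}

\end{document}
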